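# Large-data global well-posedness for equivariant Schrödinger maps from the hyperbolic plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huang, Wang and Zhao proved that 1-equivariant Schrödinger maps $\mathbb H^2\to\mathbb S^2$ equal to the north pole at the origin and at infinity are global if their energy is small. We prove that they are global for energy below $8\pi$ and scatter below $4\pi$. We obtain an explicit global existence threshold for every equivariance index $m\ge1$ and every boundary value. For $m\ge3$ we prove global well-posedness with no restriction on the energy. The proofs also apply on $\mathbb R^2$. They rest on a positive virial identity, which yields a critical spacetime estimate at every energy.

## 1. Results

Let $M$ be $\mathbb H^2$ or $\mathbb R^2$, with metric $dr^2+h(r)^2d\theta^2$. Put $(h,\kappa)=(\sinh r,1)$ on $\mathbb H^2$ and $(h,\kappa)=(r,0)$ on $\mathbb R^2$. Let $k=(0,0,1)$, let $\mathcal R_\alpha$ be the rotation by $\alpha$ about $k$, and fix an integer $m\ge1$. We study
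$$\mathbf u_t=\mathbf u\times\Delta\mathbf u,\qquad \mathbf u(t,r,\theta)=\mathcal R_{m\theta}u(t,r)\in\mathbb S^2,$$
with conserved energy $E=\frac12\int_M|d\mathbf u|^2$.

A finite-energy profile $u$ tends to a pole as $r\to0$ and has a limit $u(\infty)$. By symmetry we take $u(0)=k$. Let $\mathcal E$ be the space of these profiles, with distance $\|d\mathbf u-d\tilde{\mathbf u}\|_{L^2}$.

A map is *regular* if $d\mathbf u\in H^2$, with covariant derivatives. This is the space $\mathfrak H^3$ of [HWZ]. As in [HWZ], solutions in $\mathcal E$ are defined as the unique limits of regular solutions; see Proposition 3.

### Previous results

On $\mathbb H^2$, Huang, Wang and Zhao [HWZ, Theorem 1.2] treat $m=1$ and $u(\infty)=k$. They prove local well-posedness for $E<4\pi$ and global well-posedness for sufficiently small $E$. Lawrie, Lührmann, Oh and Shahshahani [LLOS] and Li [Li] prove asymptotic stability of certain harmonic maps under small perturbations, without symmetry. I know of no large-data global result on $\mathbb H^2$.

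On $\mathbb R^2$, the following is known.

- Bejenaru, Ionescu, Kenig and Tataru [BIKT] prove global existence and scattering for $m=1$ and $E<4\pi$.
- Solutions near harmonic maps are global for $m\ge3$ [GKT, GNT] and for $m=2$ [BPT].
- Finite-time blow-up occurs for $m=1$, in degree one [MRR, P]. Infinite-time bubble towers exist for $m\ge3$ [Y].
- Without equivariance, scattering can fail below $4\pi$ [W, CH].

### New results

**Theorem 1.** *Let $M=\mathbb H^2$ or $\mathbb R^2$, $m\ge1$, and $u_0\in\mathcal E$.*

*(a) There is a unique maximal solution $u\in C(I;\mathcal E)$. It depends continuously on $u_0$ and is regular if $u_0$ is. If $T_*=\sup I<\infty$, then $u(t_n,r_n)\to-k$ for some $t_n\uparrow T_*$ and $r_n\to0$.*

*(b) If $E(u_0)<2\pi m\,(3+u_{0,3}(\infty))$, then $I=\mathbb R$. In particular, this holds if $u_0(\infty)=k$ and $E(u_0)<8\pi m$.*

*(c) If $m\ge3$, then $I=\mathbb R$ for every $u_0\in\mathcal E$.*

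The next statement uses the usual differentiated fields $\psi_\pm$, recalled in Section 2, and the operator
$$L=-\partial_r^2+\frac{35}{4r^2}+\frac\kappa4\quad\text{on }L^2(\mathbb R_+,dr).$$

**Theorem 2.** *Let $u_0\in\mathcal E$ and $u_0(\infty)=k$.*

*(a) Suppose $M=\mathbb H^2$, $m=1$ and $E<4\pi$. Then $\|d\mathbf u\|_{L^4(\mathbb R\times M)}\le C(E)$. As $t\to\infty$, $u(t)\to k$ uniformly, and $h^{1/2}\psi_\pm(t)-e^{-itL}g_\infty\to0$ in $L^2(dr)$ for some $g_\infty$.*

*(b) Suppose $M=\mathbb R^2$, $m\ge1$ and $E<8\pi m$. Then $\|d\mathbf u\|_{L^4(\mathbb R\times M)}\le C(E,m)$, and $e^{i(m\pm1)\theta}\psi_\pm$ scatter in $L^2(\mathbb R^2)$ to free Schrödinger waves.*

*The same statements hold backward in time.*

Thus every local solution in [HWZ, Theorem 1.2] is global and scatters. For $m=1,2$, we do not decide whether the threshold in Theorem 1(b) is sharp on $\mathbb H^2$.

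Apart from classical linear estimates, we use one outside result.

**(L)** ([HWZ, Theorem 1.1 and its proof] on $\mathbb H^2$; [Mc] on $\mathbb R^2$.) *Regular data have a unique solution with $d\mathbf u\in L^\infty_tH^2$, on a time interval depending only on $\|d\mathbf u_0\|_{H^2}$.*

Several ideas come from earlier work. The gauge is from [CSU, GKT, BIKT]. Bounded functions of the dilation generator are familiar in scattering theory [S]. Averaging a virial functional over many scales is in the spirit of [D]. The correction in Section 6 is inspired by the normal form of [GNT], and Section 7 adapts the momentum identity of [BIKT].

**Notation.** Implicit constants depend only on $m$ and an upper bound for $E$, unless stated otherwise. For complex numbers, $x\cdot y=\operatorname{Re}(\bar xy)$. We use the coordinates
$$s=\log r,\qquad \sigma=\log(2\tanh(r/2))\ \text{ on }\mathbb H^2,\qquad \sigma=s\ \text{ on }\mathbb R^2.$$
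Put $\mu=r/h$. Then $\partial_\sigma=h\partial_r$ and $d\sigma=\mu\,ds$. Also $e^\sigma\le r\le h$, and $h\approx e^\sigma$ for $\sigma\le0$. The spaces $L^p_r,L^p_s,L^p_\sigma$ have measures $dr,ds,d\sigma$.

## 2. The gauge and the local theory

Choose a unit tangent field $e$ along $u$, parallel in $r$, and identify $T_u\mathbb S^2$ with $\mathbb C$ using $(e,u\times e)$. Let $p$, $q$, $\tau$ represent $u_\sigma$, $m(k-u_3u)$ and the tension field. Set
$$a=mu_3,\qquad f_\pm=p\pm q,\qquad \psi_\pm=f_\pm/h,\qquad\Psi=(\psi_+,\psi_-).$$
Then $E=\pi\int(|p|^2+|q|^2)d\sigma$ and $|\Psi|^2=2|d\mathbf u|^2$. Direct differentiation gives
$$|q|^2=m^2-a^2,\qquad a_\sigma=q\cdot p,\qquad q_\sigma=-ap,\tag{2.1}$$
$$T:=h^2\tau=p_\sigma+aq=(\partial_\sigma\pm a)f_\pm,\qquad p\cdot T=\tfrac12\partial_\sigma(|p|^2-|q|^2).\tag{2.2}$$

A regular solution stays equivariant by uniqueness. It preserves $u(0)$ by continuity, and it preserves $u(\infty)$ because $\mathbf u_t\in L^2$. Put $A=e_t\cdot(u\times e)$ and $D_t=\partial_t+iA$. Since $u_t$ is represented by $i\tau$,
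$$D_tp=i\tau_\sigma,\qquad D_tq=-ia\tau,\qquad a_t=q\cdot i\tau,\qquad A_\sigma=-p\cdot\tau.\tag{2.3}$$
Rotate the frame by a function of time so that $A\to0$ as $r\to\infty$. Then
$$A=-\tfrac12\psi_+\!\cdot\psi_-+\int_r^\infty\frac{h'}h\,\psi_+\!\cdot\psi_-\,dr,\qquad a-m=\tfrac14\int_0^r(|\psi_+|^2-|\psi_-|^2)h\,dr.$$
The equation $D_t\psi_\pm=i(\partial_r\mp a/h)\tau$ becomes
$$\Big(i\partial_t+\partial_r^2+\frac{h'}h\partial_r-\frac{1+m^2\pm2mh'}{h^2}\Big)\psi_\pm=\Big(A+\frac{\pm2h'(a-m)-|q|^2\mp q\cdot p}{h^2}\Big)\psi_\pm.\tag{2.4}$$

The potential on the right is quadratic in $\Psi$. Since $h'/h^2\le(\int_0^rh)^{-1}$, Hardy's inequalities show that it and $A$ come from bounded bilinear maps $L^{2j}(M)\times L^{2j}(M)\to L^j(M)$, for $j=2,3$.

The substitution $(h/r)^{1/2}e^{i(m\pm1)\theta}\psi_\pm$ turns the spatial operator on the left into $\Delta_{\mathbb R^2}$ plus a bounded real potential. As $h\ge r$, the $L^4(M)$ Strichartz estimates hold locally in time.

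The usual contraction argument therefore solves (2.4) uniquely in $C_tL^2\cap L^4_{t,x}$, for any $L^2$ data. The dependence on the data is locally Lipschitz. The solution continues past any finite time up to which its $L^4_{t,x}$ norm is finite. Regular maps give solutions in this class, since their transformed fields lie in $H^1(\mathbb R^2)$.

**Proposition 3.** *Let $u_0\in\mathcal E$, and let $I$ be the lifespan of the corresponding solution of (2.4). There is $u\in C(I;\mathcal E)$ with fields $\Psi$ and the following property. If regular data $u_{0,n}$ converge to $u_0$ and $J\subset I$ is a compact interval containing $0$, then their regular solutions exist on $J$ for large $n$ and converge to $u$ in $C(J;\mathcal E)$.*

*Proof.* We first show that a regular solution stays regular while $\Psi$ exists. Constants in this proof may depend on the solution and on $J$.

Lipschitz dependence, applied to time translates, bounds $\|\partial_t\Psi\|_2$ on $J$. Since $|\nabla\tau|^2=|\tau_r|^2+a^2h^{-2}|\tau|^2$, we get
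$$\|\nabla\tau\|_2\lesssim\|\partial_t\Psi\|_2+\|A\Psi\|_2\lesssim1+\|d\mathbf u\|_6^3.$$
The Weitzenböck formula gives $\nabla^*\nabla d\mathbf u=-\nabla\tau+O(|d\mathbf u|+|d\mathbf u|^3)$. Integrating by parts and using $\|\nabla d\mathbf u\|_3^2\lesssim\|d\mathbf u\|_6\|\nabla^2d\mathbf u\|_2$, we obtain
$$\|d\mathbf u\|_{H^2}\lesssim\|\nabla\tau\|_2+\|d\mathbf u\|_2+\|d\mathbf u\|_6^3\lesssim1+\|d\mathbf u\|_6^3.$$
Agmon's inequality $\|d\mathbf u\|_\infty^2\lesssim\|d\mathbf u\|_2\|d\mathbf u\|_{H^2}$ gives, for every $\lambda>0$,
$$\|d\mathbf u\|_6^3\lesssim\lambda^2+\|d\mathbf u\|_{H^2}\|\Psi1_{|\Psi|>\lambda}\|_2.$$
Because $\Psi(J)$ is compact in $L^2$, the last factor tends to zero uniformly as $\lambda\to\infty$. Thus $\|d\mathbf u\|_{H^2}$ stays bounded, and (L) continues the solution.

Smooth profiles that are constant near both ends are dense in $\mathcal E$, and they are regular. If $u_{0,n}\to u_0$, choose initial frames converging at one point. They then converge locally uniformly, so $\Psi_n(0)\to\Psi(0)$ in $L^2$. Hence $\Psi_n\to\Psi$ in $C(J;L^2)$.

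Let $O_n=(u_n,e_n,u_n\times e_n)\in SO(3)$. The matrix $O_n^{-1}\partial_\sigma O_n$ is linear in $p_n$ and converges in $C_tL^2_\sigma$. The matrix $O_n^{-1}\partial_tO_n$ is linear in $(\tau_n,A_n)$ and converges in $C_tH^{-1}_{\rm loc}$. Therefore, as $n,n'\to\infty$, the $\sigma$- and $t$-derivatives of $O_nO_{n'}^{-1}$ tend to zero in these respective spaces.

It follows that $O_n$ converges locally uniformly. Together with the convergence of $p_n$ and $q_n$, this gives convergence in $C(J;\mathcal E)$. Interlacing sequences shows that the limit is unique. ∎

The same argument proves continuous dependence. The limit conserves $E$ and $u(\infty)$, and it satisfies
$$h^2u_t=\partial_\sigma(u\times u_\sigma)+m^2u_3\,u\times k\tag{2.5}$$
in distributions.

## 3. A virial identity and the radiation field

Define the local energy
$$\mathcal L=\int\big(|p|^2/h'+|q|^2\big)d\sigma\le E/\pi.$$

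**Lemma 4.** *For a regular solution there is $\Phi$, bounded in $L^1_s$ locally in time, such that*
$$\partial_t\big(\mu\operatorname{Im}\bar pT\big)=\partial_\sigma\Phi+2h^2|\tau|^2-\tfrac14(\mu h^{-2})_\sigma|f_+f_-|^2-\tfrac\kappa2|p|^2+\kappa\,O\big(|p|^2/h'+|q|^2\big).$$

The quartic term is nonnegative, because $\mu h^{-2}=r/h^3$ is decreasing. This requires no condition on the image of $u$.

*Proof.* By (2.3),
$$D_tT=i\tau_{\sigma\sigma}-ia^2\tau+i(p\cdot\tau)p+(q\cdot i\tau)q.\tag{3.1}$$
Put $\Phi_0=p\cdot\tau_\sigma-p_\sigma\cdot\tau$. Using $p_{\sigma\sigma}=T_\sigma-(q\cdot p)q+a^2p$, we find
$$\partial_t\operatorname{Im}\bar pT=\partial_\sigma\Phi_0+(T_\sigma\cdot\tau-T\cdot\tau_\sigma)+\big((p^2-q^2)\bar p\big)\cdot\tau.$$
The middle term is $2h'h^2|\tau|^2$. For the last term, note that
$$(p^2-q^2)\bar p=\tfrac12\big(|f_+|^2f_-+|f_-|^2f_+\big),\qquad f_\pm\cdot T=\tfrac12\partial_\sigma|f_\pm|^2\pm a|f_\pm|^2.$$
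The terms containing $a$ cancel, leaving $\frac14h^{-2}\partial_\sigma|f_+f_-|^2$.

Now multiply by $\mu$ and move the derivatives onto the weights. Use (2.2) and
$$\Phi_0=\partial_\sigma(p\cdot\tau)-2h^2|\tau|^2+2aq\cdot\tau,\qquad \mu h'+\mu_\sigma=1,$$
$$aq\cdot T=\partial_\sigma(aq\cdot p)+O(|p|^2+|q|^2).$$
This produces the first three terms of the lemma, with
$$\Phi=\mu\Phi_0-\mu_\sigma p\cdot\tau+h^{-2}\Big(\tfrac\mu4|f_+f_-|^2+\tfrac12\mu_{\sigma\sigma}(|p|^2-|q|^2)-2\mu_\sigma aq\cdot p\Big).$$
The remainder is
$$-\tfrac12(h^{-2}\mu_{\sigma\sigma})_\sigma(|p|^2-|q|^2)+2(h^{-2}\mu_\sigma)_\sigma\,aq\cdot p+O\big(h^{-2}|\mu_\sigma|(|p|^2+|q|^2)\big).$$
It vanishes on $\mathbb R^2$. On $\mathbb H^2$ it has the stated form, because
$$(h^{-2}\mu_{\sigma\sigma})_\sigma=1+3h^{-2}\mu_\sigma,\quad h^{-2}\mu_\sigma=O(\langle r\rangle e^{-2r}),\quad(h^{-2}\mu_\sigma)_\sigma=O(\langle r\rangle e^{-r}).$$
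Finally,
$$\|\Phi\|_{L^1_s}\lesssim\int\big(|d\mathbf u||\nabla\tau|+|\tau|^2+|d\mathbf u|^2+|d\mathbf u|^4\big)h\,dr+\int_0^1|d\mathbf u||\tau|\,dr.$$
This is finite since $d\mathbf u\in L^2\cap L^\infty$ and $\tau\in H^1(M)\subset L^4(M)$. ∎

We next introduce a field that vanishes on harmonic maps. For any finite-energy map, set
$$b(\sigma)=\int_{-\infty}^\sigma e^{-2(\sigma-\sigma')}(2p-aq)\,d\sigma',\qquad z=p-b.$$
Then
$$(\partial_\sigma+2)z=T,\qquad b_\sigma=2z-aq,\qquad \|z\|_{L^2_\sigma}+\|b\|_{H^1_\sigma}\lesssim1.\tag{3.2}$$
In particular $a,q,b$ are bounded, and their $\sigma$-derivatives are $O(1+|z|)$.

We use three normalizations of $z$ and two norms:
$$g=h^{-1/2}z,\quad Z=r^{1/2}g,\quad w=r^{-1/2}g,\qquad X=\|z/r\|_{L^2_\sigma}=\|w\|_{L^2_s},\quad Y=\|g\|_\infty^2.$$
Thus $\|Z\|_{L^2_s}=\|g\|_{L^2_r}=\|z\|_{L^2_\sigma}\lesssim1$ and $|Z|^2\le rY$.

A calculation gives
$$-h^{-1/2}(\partial_\sigma-2)h^{-2}(\partial_\sigma+2)h^{1/2}=L+W,\qquad W=\frac{19/4+4h'}{h^2}-\frac{35}{4r^2}.\tag{3.3}$$
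Here $|W|+|W_s|\lesssim r^{-2}$ and $r^2W\ge-35/4$.

For regular solutions $T/h\in L^2_\sigma$. Hence (3.2) and (2.3) give $w\in H^1_s$, $Y<\infty$ and $Z_t\in L^2_s$, locally uniformly in time. The quadratic form of (3.3) gives
$$\int h^2|\tau|^2d\sigma\ge\int\big(|w_s|^2+\tfrac14|w|^2\big)ds+\tfrac\kappa4\|z\|_{L^2_\sigma}^2.\tag{3.4}$$

**Lemma 5.** *For a regular solution, $(i\partial_t-L)g=r^{-1/2}N$, or equivalently*
$$iZ_t+r^{-1}(\partial_s^2-9)w-\tfrac\kappa4Z=N,\qquad N=\nabla_\zeta H(t,s,Z)+S,\tag{3.5}$$
*where $H$ and $S$ have the following properties.*

*(i) $H=H_2+H_3+H_4$, with $H_j$ a real homogeneous polynomial of degree $j$ in $\zeta\in\mathbb R^2$. Its coefficients are $O(r^{-2})$, and their $s$-derivatives are $O(r^{-2}(1+|Z|)^{4-j})$.*

*(ii) $\|rS\|_{L^2_s}\lesssim X+(XY)^{1/2}$ and $\|rS_s\|_{L^2_s}\lesssim X+Y$.*

*Proof.* Define $R$ by $D_tz=i(\partial_\sigma-2)\tau-iR$. Since $(\partial_\sigma+2)D_tz=D_tT+iA_\sigma z$, equation (3.1) gives
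$$(\partial_\sigma+2)R=(a^2-4)\tau-(iq\cdot\tau)iq-(p\cdot\tau)b.$$
Put $\nu=b\cdot z+\frac12|z|^2$, so that $\nu_\sigma=p\cdot z_\sigma+b_\sigma\cdot z$. Define
$$V=A+h^{-2}\nu,\qquad R_1=R-h^{-2}\big[(a^2-4)z-(iq\cdot z)iq-\nu b\big].$$
Differentiate these and insert $\tau=h^{-2}(z_\sigma+2z)$. All terms containing $z_\sigma$ cancel, and we get
$$|V_\sigma|\lesssim h'h^{-2}(1+|z|^2),\qquad |(\partial_\sigma+2)R_1|\lesssim h'h^{-2}(|z|+|z|^3).\tag{3.6}$$
By (3.3), equation (3.5) holds with $S=\mu^{1/2}R_1$ and
$$2H=(V+W)|\zeta|^2+h^{-2}\Big[(a^2-4)|\zeta|^2-(iq\cdot\zeta)^2-\big(b\cdot\zeta+\tfrac12\mu^{-1/2}|\zeta|^2\big)^2\Big].$$

By (3.6), $|V_s|\lesssim r^{-2}(1+|Z|^2)$. As $V\to0$ at infinity, integration gives $|V|\lesssim r^{-2}$. The $s$-derivatives of $a,q,b$ are $O(1+|Z|)$. The functions $h^{-2}\mu^{-j/2}$ for $j=0,1,2$, and their $s$-derivatives, are $O(r^{-2})$. This proves (i).

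For (ii), regularity gives $e^\sigma R_1\in L^2_\sigma$ near $-\infty$. Hence we may integrate (3.6) from $-\infty$ with no homogeneous term. Since $e^\sigma h'\le2h$,
$$e^\sigma|R_1|\lesssim\int_{-\infty}^\sigma e^{-(\sigma-\sigma')}h^{-1}(|z|+|z|^3)\,d\sigma'.$$
Now $\|z/h\|_{L^2_\sigma}\le X$ and $\||z|^3/h\|_{L^1_\sigma}\lesssim(XY)^{1/2}$. Thus
$$\|e^\sigma R_1\|_{L^2_\sigma\cap L^\infty}\lesssim X+(XY)^{1/2}.$$
Because $r(1+\kappa r)e^{-\sigma}\in L^\infty+L^2_\sigma$, the same bound holds for $\|r(1+\kappa r)R_1\|_{L^2_\sigma}$. This gives the first estimate.

For the second, write $S_s=\mu^{1/2}(\mu\,\partial_\sigma R_1+\frac12\mu_\sigma R_1)$. Then use (3.6), together with $|\mu_\sigma|\le\kappa r$, $r\mu h'h^{-2}\lesssim h^{-1}$ and $\||z|^3/h\|_{L^2_\sigma}\lesssim Y$. ∎

## 4. A spacetime estimate at every energy

**Theorem 6.** *Every solution in $\mathcal E$ satisfies, on any interval $J$ in its lifespan,*
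$$\int_J(X^2+Y^2)\,dt\lesssim1+\kappa\int_J\mathcal L\,dt.\tag{4.1}$$
*If the right side is finite, in particular if $J$ is bounded, then $e^{itL}g(t)$ converges in $L^2_r$ at the endpoints of $J$.*

*Proof.* Until Step 5, the solution is regular and $J$ is compact.

**Step 1: $X$ controls $Y$.** The operator $L-\kappa/4$ is unitarily equivalent to $-\Delta$ on radial functions in $\mathbb R^8$. Kato's smoothing estimate [KY] therefore gives
$$\|r^{-1}e^{-itL}g_0\|_{L^2_tL^2_r}\lesssim\|g_0\|_{L^2_r}.$$
The kernel of $e^{-itL}$ has modulus
$$\frac{\sqrt{rr'}}{2|t|}\,\Big|J_3\Big(\frac{rr'}{2|t|}\Big)\Big|\lesssim|t|^{-1/2},$$
where $J_3$ is the Bessel function. By $TT^*$, $\|e^{-itL}g_0\|_{L^4_tL^\infty_r}\lesssim\|g_0\|_{L^2_r}$. By duality and the Christ–Kiselev lemma [CK], the Duhamel operator maps both $r^{-1}L^2_tL^2_r$ and $L^{4/3}_tL^1_r$ to $L^4_tL^\infty_r$.

We have $|\nabla H(Z)|\lesssim r^{-2}(|Z|+|Z|^3)$. Put $S$ and the linear part in the first forcing space. Put the cubic part in the second, using
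$$\|r^{-5/2}|Z|^3\|_{L^1_r}\lesssim XY^{1/2}.$$
On an interval where $\|X\|_{L^2_t}\le\eta\le1$, this gives
$$\|Y\|_{L^2_t}^{1/2}\lesssim1+\eta^{1/2}\|Y\|_{L^2_t}^{1/2}.$$
Fix $\eta$ small and divide $J$ into at most $1+\eta^{-2}\int_JX^2$ such intervals. Then
$$\int_JY^2\,dt\lesssim1+\int_JX^2\,dt.\tag{4.2}$$

**Step 2: the difference of two virials is bounded.** For a cutoff $\chi(s)$, (3.2) gives
$$\int\chi\mu\operatorname{Im}(\bar pT)\,d\sigma-\int\chi\operatorname{Im}(\bar ZZ_s)\,ds=\operatorname{Im}\int z\,(2-\partial_\sigma)(\chi\mu\bar b)\,d\sigma.$$
Take $\chi=\chi_0(s/\lambda)$, with $\chi_0\ge0$ a bump equal to $1$ near $0$, and let $\lambda\to\infty$. The right side tends to
$$B=\operatorname{Im}\int z\,(2-\partial_\sigma)(\mu\bar b)\,d\sigma.$$
By (3.2) and $\mu_\sigma\in L^2_\sigma$, we have $|B|\lesssim1$.

By (3.5),
$$\frac d{dt}\int\chi\operatorname{Im}(\bar ZZ_s)\,ds=\operatorname{Im}\int\bar Z_t(2\chi Z_s+\chi_sZ)\,ds\longrightarrow2\int\big(|w_s|^2+9|w|^2+N\cdot Z_s\big)ds.$$
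The cutoff errors vanish because $w\in H^1_s$ and $rN\in L^2_s$. Those in Lemma 4 vanish because $\Phi\in L^1_s$. Using (3.4) and dropping the nonnegative quartic term, we get
$$\dot B\ge-\tfrac{35}2X^2-2\int N\cdot Z_s\,ds+\tfrac\kappa2\big(\|z\|_{L^2_\sigma}^2-\|p\|_{L^2_\sigma}^2\big)-C\kappa\mathcal L$$
in the sense of distributions in time.

On $\mathbb H^2$ we have $\|\langle r\rangle b\|_{L^2_\sigma}^2\lesssim\mathcal L$. For $r\le1$ this is Young's inequality. For $r\ge1$ it follows from
$$|b(r)|\lesssim\mathcal L^{1/2}+\int_1^r|p|h^{-1}dr\lesssim(r\mathcal L)^{1/2}.$$
Since $p=z+b$, we conclude that
$$\dot B\ge-\tfrac{35}2X^2-2\int N\cdot Z_s\,ds-C\kappa(\mathcal L+X\mathcal L^{1/2}).\tag{4.3}$$

**Step 3: truncation.** In Steps 3 and 4, norms and pairings are those of $L^2_s$. Let $D=-i\partial_s$. For $K\ge128$, put
$$F_K(\xi)=K\arctan\frac\xi K,\qquad\beta_K(\xi)=\frac{F_K(\xi)}\xi=\int_0^1\frac{dy}{1+y^2\xi^2/K^2},\qquad\rho_K(\xi)=\min(\langle\xi\rangle,K).$$
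Define
$$Z_K=\beta_K(D)Z,\quad Z^K=Z-Z_K,\quad P_K=\langle F_K(D)Z,Z\rangle,\quad d_K=\|\rho_K(D)w\|.$$
Then $|P_K|\lesssim K$ and $d_K\ge X$.

The kernel of $\beta_K(D)$ is an average of the kernels $\frac\lambda2e^{-\lambda|s|}$ with $\lambda\ge K$. So $\beta_K(D)$ is uniformly bounded on $r^\alpha L^2_s$ and $r^\alpha L^\infty$ for $0\le\alpha\le1$. Consequently $\mathcal Z=|Z|+|Z_K|$ satisfies
$$\|\mathcal Z\|\lesssim1,\qquad\|\mathcal Z/r\|\lesssim X,\qquad\mathcal Z^2\lesssim rY.\tag{4.4}$$

For these multipliers, $r^{-\alpha}F(D)r^\alpha=F(D-i\alpha)$. Moreover $|F_K(\xi-i\alpha)|+K|1-\beta_K(\xi-i\alpha)|\lesssim\rho_K(\xi)$. Hence
$$\|r^{-\alpha}\partial_sZ_K\|+K\|r^{-\alpha}Z^K\|\lesssim\|\rho_K(D)(r^{-\alpha}Z)\|,\qquad\alpha=\tfrac12,1.\tag{4.5}$$

By (3.5) and Plancherel's theorem,
$$\dot P_K=2\int(\xi^2+9)\operatorname{Im}F_K(\xi+i)\,|\hat w|^2d\xi+2\int N\cdot\partial_sZ_K\,ds.$$
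Here
$$\operatorname{Im}F_K(\xi+i)=\frac K4\log\frac{\xi^2+(K+1)^2}{\xi^2+(K-1)^2}\ge\frac{K^2}{\xi^2+(K+1)^2}.$$
After multiplication by $\xi^2+9$, the last expression is comparable to $\rho_K^2$ and is at least $8.8>35/4$. Adding (4.3) therefore gives
$$\frac d{dt}(B+P_K)\ge c\,d_K^2-2\int N\cdot\partial_sZ^K\,ds-C\kappa\mathcal L.\tag{4.6}$$

To estimate the error, integrate $\partial_s[H(s,Z)-H(s,Z_K)]$ over $\mathbb R$. Writing $H_s$ for the derivative of the coefficients, we get
$$\int\nabla H(Z)\cdot\partial_sZ^K=-\int\big(\nabla H(Z)-\nabla H(Z_K)\big)\cdot\partial_sZ_K-\int\big(H_s(Z)-H_s(Z_K)\big).$$
By Lemma 5(i), the right side is bounded by a constant times
$$\int r^{-2}|Z^K|\big[(1+\mathcal Z^2)|\partial_sZ_K|+\mathcal Z+\mathcal Z^3\big]ds.$$
Also $|\int S\cdot\partial_sZ^K|\le\|rS_s\|\,\|Z^K/r\|$. Apply (4.4) and (4.5), with $\alpha=\frac12$ for the term $\mathcal Z^2|\partial_sZ_K|$ and $\alpha=1$ for the others. The result is
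$$\Big|\int N\cdot\partial_sZ^K\,ds\Big|\lesssim K^{-1}d_K(d_K+Y)+YK^{-1}\|\rho_K(D)g\|^2.\tag{4.7}$$

**Step 4: summation in $K$.** Let $K$ run over $n$ consecutive powers of two, from $K_0$ to $K_1$. Fix $K_0$ so large that the term $K^{-1}d_K^2$ is absorbed in (4.6).

The remaining errors have a sum whose constant does not grow with $n$. Indeed, $\sum_KK^{-1}\rho_K^2\lesssim\rho_{K_1}$. The function
$$\Lambda(\xi)=K_1\Big(\frac{\xi^2+4}{\xi^2+K_1^2}\Big)^{1/2}$$
is analytic in $|\operatorname{Im}\xi|\le1$, and there $|\Lambda(\xi)|\approx\rho_{K_1}(\operatorname{Re}\xi)$. Since $g=r^{1/2}w=r^{-1/2}Z$,
$$\sum_KK^{-1}\|\rho_K(D)g\|^2\lesssim\langle\Lambda(D)g,g\rangle=\langle\Lambda(D-\tfrac i2)w,Z\rangle\lesssim d_{K_1}.$$
Also $\sum_KK^{-1}d_K\le d_{K_1}$. Therefore
$$\frac d{dt}\sum_K(B+P_K)\ge\frac c2\sum_Kd_K^2-CYd_{K_1}-Cn\kappa\mathcal L\ge\frac{cn}4X^2-C'Y^2-Cn\kappa\mathcal L,$$
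with $c,C,C'$ independent of $n$. Integrating and using (4.2) gives
$$n\int_JX^2\,dt\lesssim K_1+\int_JX^2\,dt+n\kappa\int_J\mathcal L\,dt.$$
Choosing $n$ large proves (4.1).

**Step 5: limits.** Lemma 5 gives $\|rN\|_{L^2_s}\lesssim X+Y$. By the dual smoothing estimate, any $t_0<\dots<t_l$ in $J$ satisfy
$$\sum_j\|e^{it_{j+1}L}g(t_{j+1})-e^{it_jL}g(t_j)\|_{L^2_r}^2\lesssim1+\kappa\int_J\mathcal L\,dt.\tag{4.8}$$
For the approximations in Proposition 3, $z_n\to z$ in $C_tL^2_\sigma$ and $\mathcal L_n\to\mathcal L$ uniformly. So (4.8), and (4.1) by Fatou's lemma, extend to solutions in $\mathcal E$. They extend to noncompact $J$ by exhaustion. Finally, (4.8) implies the Cauchy property at the endpoints. ∎

## 5. Proof of Theorem 1(a) and (b)

By (2.1) and (3.2), the bounded functions $f_\pm-z=b\pm q$ satisfy
$$(\partial_\sigma\pm a)(f_\pm-z)=(2\mp a)z.$$
Suppose that $\int_\alpha^\beta(m-a)\,d\sigma\le C_0$. This holds with $C_0=C_0(\delta,E)$ if $u_3\ge-1+\delta$ on $(\alpha,\beta)$, because then $m-a\le|q|^2/(m\delta)$.

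Integrating the equations gives the following bounds on $(\alpha,\beta)$, with constants depending on $C_0$:
$$|f_--z|(\sigma)\lesssim e^{m(\sigma-\beta)}+\int_\sigma^\beta e^{m(\sigma-\sigma')}|z|\,d\sigma',\tag{5.1}$$
$$|f_+-z|(\sigma)\lesssim\int_{-\infty}^\sigma e^{m(\sigma'-\sigma)}|z|\,d\sigma'\qquad\text{if }\alpha=-\infty.\tag{5.2}$$
We also record that
$$\|\Psi\|_{L^4(M)}^4\approx\sum_\pm\|h^{-1/2}f_\pm\|_{L^4_\sigma}^4,\qquad\|h^{-1/2}z\|_{L^4_\sigma}^4\lesssim XY.\tag{5.3}$$

In (a), only the last assertion remains to be proved. If it fails, then $u_3\ge-1+\delta$ on some set $[t_0,T_*)\times(-\infty,\sigma_0]$, with $\sigma_0\le0$. Allow constants to depend on $\delta$ and $\sigma_0$. Since $m>\frac12$, (5.1), (5.2) and Young's inequality give
$$\|e^{-\sigma/2}(f_\pm-z)\|_{L^4(\sigma<\sigma_0)}\lesssim1+\|e^{-\sigma/2}z\|_{L^2(\sigma<\sigma_0)}\lesssim1+X^{1/2}.$$
On $\sigma\ge\sigma_0$, use the boundedness of $b\pm q$ in $L^4_\sigma$. Thus
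$$\|\Psi\|_{L^4(M)}^4\lesssim1+X^2+XY.$$
By Theorem 6 this is integrable up to $T_*$. So $\Psi$ continues past $T_*$, a contradiction.

For (b), (2.1) gives, at every point $(t,r)$,
$$E\ge2\pi\int|a_\sigma|\,d\sigma\ge2\pi m\big(1+u_3(\infty)-2u_3(t,r)\big).\tag{5.4}$$
Under the hypothesis of (b), $u_3$ is therefore bounded away from $-1$, and (a) gives $T_*=\infty$. Negative times follow from the symmetry $u(t)\mapsto(u_1,-u_2,u_3)(-t)$. ∎

## 6. Proof of Theorem 1(c)

Let $m\ge3$ and suppose $T_*<\infty$. We show that the outermost crossing of the equator cannot reach the origin.

**Step 1: setup.** By Theorem 6, $X\in L^2(0,T_*)$, and $\{z(t):0\le t<T_*\}$ is precompact in $L^2_\sigma$.

By (2.5), $u_t$ is bounded in $H^{-1}_{\rm loc}$, while $u$ is bounded in $H^1_{\rm loc}$. So as $t\uparrow T_*$, $u(t)$ converges locally uniformly in $\sigma$ to a finite-energy profile $u^*$.

The limit $u^*(r=0)$ is a pole. If it is $-k$, replace $u$ by $(u_1,-u_2,-u_3)$ and rotate the frame accordingly. This preserves (2.5), changes the signs of $a$ and $q$, and leaves $p$ and $z$ unchanged. Estimate (5.1) does not use the value of $u$ at the origin. We may therefore assume $u^*(r=0)=k$, allowing $u(t,0)=\pm k$.

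Fix a small $\varepsilon=\varepsilon(E,m)>0$. Choose $\sigma_0\le0$ such that
$$u_3^*\ge\tfrac12\ \text{ on }(-\infty,\sigma_0],\qquad\sup_{0\le t<T_*}\|z(t)\|_{L^2(\sigma<\sigma_0)}\le\varepsilon.$$
Put $\sigma_1=\sigma_0+\log\varepsilon$ and $\Xi=X+e^{-\sigma_1}\in L^2(0,T_*)$. Choose $t_0$ so that $u_3>0$ on $[t_0,T_*)\times[\sigma_1-10,\sigma_0]$.

Call $t\in[t_0,T_*)$ *active* if $u_3(t,\cdot)$ has a zero below $\sigma_0$, and let $\ell_0(t)<\sigma_1-10$ be the largest such zero. Active times exist. This is clear if $u(t,0)=-k$, and otherwise it follows from Theorem 1(a).

**Step 2: the outermost bubble.** Use the stereographic coordinate
$$v=\frac{u_1+iu_2}{1+u_3},\qquad y=v_\sigma+mv,\qquad |y|=\tfrac12(1+|v|^2)|f_-|.$$
Where $u\ne-k$, the equation is
$$h^2v_t=i\Big(y_\sigma+\gamma(v)y-\frac{2\bar vy^2}{1+|v|^2}\Big),\qquad\gamma(v)=-m+\frac{4m|v|^2}{1+|v|^2}.\tag{6.1}$$
By approximation, this holds for solutions in $\mathcal E$, with right side in $C_tH^{-1}_{\rm loc}$.

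At an active time, (5.1) applies on $(\ell_0-4,\sigma_0)$ with $C_0\lesssim1$. On $\Omega=[\ell_0-4,\sigma_1]$ it gives $\|f_-\|_{L^2(\Omega)}\lesssim\varepsilon$. Since $m>1$, it also gives $\|e^{-\sigma}f_-\|_{L^2(\Omega)}\lesssim\Xi$.

We have $|v(\ell_0)|=1$, and $|v|\le1$ on $[\ell_0,\sigma_0]$. Integrate $v_\sigma+mv=y$ from $\ell_0$, using a continuity argument on $[\ell_0-4,\ell_0]$. This yields
$$v=v(\ell_0)e^{-m(\sigma-\ell_0)}+O(\varepsilon)\ \text{ on }\Omega,\qquad\|y\|_{L^2(\Omega)}\lesssim\varepsilon,\qquad\|e^{-\sigma}y\|_{L^2(\Omega)}\lesssim\Xi.\tag{6.2}$$
In particular $u_3<0$ at $\ell_0-\frac14$, and $u_3>0$ on $[\ell_0+\frac14,\sigma_0]$. So nearby times are active, and their last zeros lie within $\frac14$ of $\ell_0$.

Fix $0\le\varphi\in C_c^\infty(-1,1)$ with integral one, and put
$$\Gamma(t,\ell)=\int\varphi(\sigma-\ell)e^{m(\sigma-\ell)}v(t,\sigma)\,d\sigma.$$
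For $|\ell-\ell_0|\le1$ this is $C^1$. By (6.1) and (6.2),
$$\Gamma=v(\ell_0)e^{-m(\ell-\ell_0)}+O(\varepsilon),\qquad\partial_\ell\Gamma=-m\Gamma+O(\varepsilon),\qquad|\partial_t\Gamma|\lesssim e^{-\ell}\Xi.$$
Hence $|\Gamma|=1$ has a unique solution $\ell(t)=\ell_0(t)+O(\varepsilon)$ in this range, and $\ell$ is $C^1$ on the active set.

Put $Q=\Gamma(t,\ell(t))e^{-m(\sigma-\ell(t))}$. Then
$$|\dot\ell|+|Q_t|/|Q|\lesssim e^{-\ell}\Xi.\tag{6.3}$$
The function $e^{m\sigma}(v-Q)$ has derivative $e^{m\sigma}y$ and mean zero against $\varphi(\sigma-\ell)$. Thus, for $\ell\le\sigma\le\sigma_1$,
$$|v-Q|(\sigma)\le\int_{\ell-1}^{\max(\sigma,\ell+1)}e^{m(\sigma'-\sigma)}|y|\,d\sigma'.$$
It follows that
$$\|v-Q\|_{L^\infty(\ell,\sigma_1)}\lesssim\varepsilon,\qquad\|e^{-\sigma}(v-Q)\|_{L^2(\ell,\sigma_1)}\lesssim\Xi.\tag{6.4}$$

**Step 3: an almost conserved quantity.** Write $1-u_3=\omega(v)=2|v|^2/(1+|v|^2)$. By (2.5),
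$$h^2\partial_t(1-u_3)=\partial_\sigma j,\qquad j=-(u\times u_\sigma)_3\in L^1_\sigma.\tag{6.5}$$
On $\Omega$ we have $j=\nabla\omega(v)\cdot iy$.

Fix a smooth nonincreasing function $\phi_0$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\phi=\phi_0(\sigma-\ell)$ and $\chi=\phi_0(\sigma-\sigma_1+1)$, and define
$$\mathcal M=\int\Big[\phi\,(1-u_3)+(\chi-\phi)\big(\omega(Q)+\nabla\omega(Q)\cdot(v-Q)\big)\Big]h^2d\sigma.$$
By (6.2), the first term is comparable to $e^{2\ell}$. The $\omega(Q)$ term is nonnegative and $O(e^{2\ell})$. The last term is $O(\varepsilon e^{2\ell})$, by (6.4) and $m>2$. Hence
$$\mathcal M\approx e^{2\ell}.\tag{6.6}$$

The terms in $\dot{\mathcal M}$ coming from $\ell$ and $Q$ are
$$-\dot\ell\int\phi_\sigma\big[\omega(v)-\omega(Q)-\nabla\omega(Q)\cdot(v-Q)\big]h^2d\sigma+\int(\chi-\phi)\nabla^2\omega(Q)(Q_t,v-Q)\,h^2d\sigma.$$
By (6.3) and (6.4), they are bounded by a constant times
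$$e^{-\ell}\Xi\int_\ell^{\sigma_1}|Q||v-Q|e^{2\sigma}d\sigma\lesssim e^{-\ell}\Xi^2\|e^{3\sigma}Q\|_{L^2(\ell,\sigma_1)}\lesssim e^{2\ell}|\ell|^{1/2}\Xi^2.$$
The last inequality uses $m\ge3$.

For the other terms, observe that $\nabla\omega(Q)=4Q(1+|Q|^2)^{-2}$ satisfies $\partial_\sigma\nabla\omega(Q)=\gamma(Q)\nabla\omega(Q)$. Thus (6.1) gives
$$\nabla\omega(Q)\cdot h^2v_t=\partial_\sigma\big(\nabla\omega(Q)\cdot iy\big)+O\big(|Q||y|(|v-Q|+|y|)\big).$$
Together with (6.5), this shows that the remaining part of $\dot{\mathcal M}$ is
$$-\int\phi_\sigma\big(\nabla\omega(v)-\nabla\omega(Q)\big)\cdot iy-\int\chi_\sigma\nabla\omega(Q)\cdot iy+O\Big(\int_\ell^{\sigma_1}|Q||y|(|v-Q|+|y|)\Big).$$
Since $|Q|\le e^{2(\ell-\sigma)}$ for $\sigma\ge\ell$, (6.2) and (6.4) bound this by $Ce^{2\ell}\Xi^2$. We have proved that
$$\Big|\frac d{dt}\log\mathcal M\Big|\lesssim\Xi^2\,(1+|\log\mathcal M|).$$

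**Step 4: conclusion.** Let $t_1$ be active, and let $[t_1,t_2)$ be the maximal interval of active times starting there. By Gronwall's inequality and (6.6), $\ell$ is bounded below on this interval. Hence so is $\ell_0$.

If $t_2<T_*$, the zeros $\ell_0(t)$ accumulate at a zero of $u_3(t_2)$. Then $t_2$ is active, which contradicts maximality because the active set is open. If $t_2=T_*$, they accumulate at a zero of $u_3^*$ below $\sigma_0$, which contradicts the choice of $\sigma_0$. ∎

## 7. Proof of Theorem 2

Constants in this section also depend on the distance of $E$ from the relevant threshold.

**Lemma 7.** *If $M=\mathbb H^2$, $m=1$, $u(\infty)=k$ and $E<4\pi$, then $\int_{\mathbb R}\mathcal L\,dt\lesssim1$.*

*Proof.* By approximation we may assume that $u$ is regular. By (5.4), $u_3>0$. Put $\varrho=\tanh(r/2)$, so that $\varrho_\sigma=\varrho$. We first claim that
$$|v|^2\le\vartheta(1-\varrho^2),\qquad\vartheta=\frac E{8\pi-E}<1.\tag{7.1}$$
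It suffices to check this at points $\sigma$ where $|v(\sigma)|=\max_{\sigma'\ge\sigma}|v(\sigma')|$. At such a point, write $\alpha=|v|^2$ and $x=\alpha/(1-\varrho^2)$.

Since $(\varrho v)_\sigma=\varrho y$ and $v$ vanishes at $r=\infty$, the Cauchy–Schwarz inequality gives
$$\int_{\sigma'>\sigma}|y|^2d\sigma'\ge\frac{2\alpha\varrho^2}{1-\varrho^2}=2(x-\alpha).$$
Use $|p|^2+|q|^2\ge-2a_\sigma$ to the left of $\sigma$, and $|p|^2+|q|^2=2a_\sigma+|f_-|^2$ to the right. We obtain
$$\frac E{4\pi}\ge\frac{2\alpha}{1+\alpha}+\frac{2(x-\alpha)}{(1+\alpha)^2}=\frac{2(x+\alpha^2)}{(1+\alpha)^2}\ge\frac{2x}{1+x}.$$
This proves (7.1).

Next, (2.1) and (2.3) give
$$\partial_t\frac{\operatorname{Im}\bar qp}{1+a}=\partial_\sigma\frac{q\cdot\tau}{1+a}+p\cdot\tau.$$
Define
$$\mathcal P=-\int(h'-1)\frac{\operatorname{Im}\bar qp}{1+a}\,d\sigma.$$
The Poincaré inequality on $\mathbb H^2$ gives $\|hq\|_{L^2_\sigma}\lesssim1$, so $|\mathcal P|\lesssim1$.

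We have $(h'-1)_\sigma=h^2$ and $(h'-1)h^{-2}=(1-\varrho^2)/2$. Integrating by parts and using (2.2), we get
$$\dot{\mathcal P}=\int\Big[\frac{a(|p|^2+|q|^2)}{1+a}+\frac{(q\cdot p)^2}{(1+a)^2}-\frac{\varrho^2}2(|p|^2-|q|^2)\Big]d\sigma.$$
The fluxes vanish at $r=0$ and lie in $L^1_r$ near infinity, so there are no boundary terms.

Finally, $a/(1+a)=(1-|v|^2)/2$ and $1-\varrho^2\ge1/h'$. Thus (7.1) gives $\dot{\mathcal P}\ge\frac{1-\vartheta}2\mathcal L$. Integrating in time proves the lemma. ∎

In both cases of Theorem 2, Theorem 6 now gives $\int_{\mathbb R}(X^2+Y^2)dt\lesssim1$. It also gives $g(t)-e^{-itL}g_\infty\to0$ in $L^2_r$ for some $g_\infty$.

By (5.4), $u_3\ge-1+\delta$ everywhere. Integrate $(\partial_\sigma-a)q=-af_+$ from $r=\infty$, where $q=0$, and use (5.2). Since $f_-=f_+-2q$, we obtain
$$|q|+|f_\pm-z|\lesssim\int e^{-\frac34|\sigma-\sigma'|}|z(\sigma')|\,d\sigma'.\tag{7.2}$$
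By Young's inequality,
$$\|h^{-1/2}(f_\pm-z)\|_{L^4_\sigma}\lesssim\|e^{-\sigma/2}z\|_{L^2_\sigma+L^1_\sigma}\lesssim X^{1/2}.$$
The $L^1_\sigma$ norm is needed only for $r\ge1$ on $\mathbb H^2$, where it is $O(\min(X,1))$. With (5.3), this gives $\|\Psi\|_{L^4(M)}^4\lesssim X^2+XY$, and hence the global $L^4$ bound.

On $\mathbb R^2$, scattering follows from (2.4) and the Strichartz estimates.

On $\mathbb H^2$, (7.2) gives
$$\|q\|_\infty+\|f_\pm-z\|_{L^2_\sigma}\lesssim\|z\|_{L^2_\sigma+L^1_\sigma}\lesssim\|e^{-r/4}g(t)\|_{L^2_r}.$$
The right side tends to zero, by the dispersive bound for $e^{-itL}$ and density. As $u_3>0$, it follows that $u(t)\to k$ uniformly. Also $\|h^{1/2}\psi_\pm-g\|_{L^2_r}=\|f_\pm-z\|_{L^2_\sigma}\to0$. This completes the proof. ∎
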